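\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\pl}{\partial}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\ndemi}{\tfrac{n}{2}}
\newcommand{\dirac}{\boldsymbol{\delta}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rea}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Eisenstein series and spectral gap]{Equidistribution of Eisenstein series and spectral gap on all convex co-compact hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\backslash\hh^{n+1}$ be a convex co-compact hyperbolic manifold of infinite volume whose limit set has dimension $\delta$. We show that its Eisenstein series of frequency $t$ equidistribute with remainder $\mc O(t^{\delta-n})$, with no averaging and no hypothesis on $\delta$ or on the limit set. The same argument shows that every such manifold has an essential spectral gap.
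\end{abstract}

\maketitle

\section{Introduction}

On a non-compact hyperbolic manifold, the continuous spectrum of the Laplacian is parametrized by Eisenstein series, and one can ask how their mass is distributed at high frequency. For surfaces of finite area, Zelditch \cite{Ze} answered this question on average over the frequency. For the modular surface, the averaging was removed by Luo--Sarnak \cite{LS} and Jakobson \cite{Ja}.

This paper deals with convex co-compact manifolds $X=\Gamma\backslash\hh^{n+1}$ of infinite volume, where $\Gamma$ is torsion free and non-trivial. We write $\Lambda\subset S^n$ for the limit set, $\Omega$ for its complement and $\delta\in[0,n)$ for its Hausdorff dimension. In the ball model, the Eisenstein series attached to $\xi\in\Omega$ is the meromorphic continuation from $\rea(s)>\delta$ of
\[
E_X(s;m,\xi)=\sum_{\gamma\in\Gamma}P(\gamma m,\xi)^s,\qquad P(m,\xi)=\frac{1-|m|^2}{|m-\xi|^2}.
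\]

Guillarmou and Naud \cite{GN} considered the case $\delta<n/2$, in which the series converges on the line $\rea(s)=n/2$. They proved that $|E_X(\ndemi+it;\cdot,\xi)|^2$ tends weakly to $E_X(n;\cdot,\xi)$, with remainder $\mc O(t^{2\delta-n})$. For general $\delta$, Dyatlov and Guillarmou \cite{DG} obtained microlocal convergence in $L^1$ average over $\xi$ and over unit intervals of frequencies, with remainder $\mc O(t^{-1}+t^{(\delta-n)/2+\epsilon})$. Ingremeau \cite{In} proved convergence without averaging, with a stated remainder $\mc O(t^{-1}+t^{(\delta-n)/4+\epsilon})$, assuming that the resolvent is holomorphic and polynomially bounded in a strip around the critical line at high frequency.

Such a strip, called an essential spectral gap, exists on all convex co-compact surfaces by Bourgain--Dyatlov \cite{BD}, who built on Dyatlov--Zahl \cite{DZ}. Using Cohen's fractal uncertainty principle \cite{Co}, Tao \cite[Theorem A.1]{Ta} obtained a gap in all dimensions when $\Lambda$ contains no round circle, and recorded the remaining case as an open problem. See also \cite{JZZ} for quasi-Fuchsian groups. That case includes the non-Fuchsian $3$-manifolds whose convex core has totally geodesic boundary.

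Our first result removes all of these hypotheses and improves the remainder.

\begin{theorem}\label{main1}
Let $X=\Gamma\backslash\hh^{n+1}$ be convex co-compact of infinite volume and let $a\in C_0^\infty(X)$. Then as $t\to+\infty$, uniformly for $\xi$ in compact subsets of $\Omega$,
\[
\int_Xa(m)\big|E_X(\ndemi+it;m,\xi)\big|^2dv(m)=\int_Xa(m)E_X(n;m,\xi)\,dv(m)+\mc O(t^{\delta-n}).
\]
\end{theorem}

The exponent $\delta-n$ is the rate at which geodesics escape from a compact set. It is attained by cyclic groups: there $\delta=0$, and the expansion in \cite[Theorem 3]{GN} contains a non-zero oscillating term of size $t^{-n}$. We do not claim that it is attained by non-elementary groups.

To state the result in phase space, let $\mu_\xi$ be the flow-invariant measure on $S^*X$ found in \cite{GN}. Lifting $a$ to $S^*\hh^{n+1}$, it is given by
\begin{equation}\label{muxi}
\int_{S^*X}a\,d\mu_\xi=\int_{\hh^{n+1}}a\big(m,d_m\log P(m,\xi)\big)P(m,\xi)^n\,dv(m).
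\end{equation}

\begin{theorem}\label{main2}
Let $X$ be as in Theorem \ref{main1}, and let $A$ be a compactly supported classical pseudo-differential operator of order $0$ with principal symbol $a$. Then, with the same uniformity in $\xi$,
\[
\big(AE_X(\ndemi+it;\cdot,\xi),E_X(\ndemi+it;\cdot,\xi)\big)_{L^2(X)}=\int_{S^*X}a\,d\mu_\xi+\mc O(t^{-\min(1,n-\delta)}).
\]
\end{theorem}

The integral of $\mu_\xi$ over a fundamental domain of $\Gamma$ in $\Omega$ is the Liouville measure \cite[\S3]{GN}. After averaging in $\xi$, we therefore get equidistribution towards the Liouville measure, with the same remainders.

The estimate behind these theorems also settles the problem of the gap.

\begin{theorem}\label{main3}
Let $X$ be as in Theorem \ref{main1}. There exist $\beta,t_0>0$ such that the resolvent $R_X(s)=(\Delta_X-s(n-s))^{-1}$ has no pole $s=\sigma+it$ with $\sigma\geq n/2-\beta$ and $|t|\geq t_0$. Moreover, for $\chi\in C_0^\infty(X)$,
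\[
\|\chi R_X(s)\chi\|_{L^2\to L^2}\leq C|t|^{n-1}\qquad\text{when }|\sigma-n/2|\leq\beta,\ |t|\geq t_0.
\]
\end{theorem}

The proof is by contradiction and gives no value for $\beta$.

The paper is organized as follows. In \S2 we write $E_X$ as the Poisson transform of a distribution on the boundary. We then state the main estimate, Proposition \ref{key}: the terms of the series with $d(o,\gamma o)\geq\log t$ have square root cancellation. Theorems \ref{main1} and \ref{main2} are deduced from it in \S3, where the remaining terms are handled by non-stationary phase as in \cite{GN}. The estimate is proved in \S4, and Theorem \ref{main3} in \S5.

If the estimate failed, we would obtain a non-zero semi-classical measure on pairs of boundary points. As in \cite{BD}, we exploit the holes of $\Lambda$, but we need them only at the scale $1/t$ and we use no fractal uncertainty principle. A Holmgren type argument shows instead that the measure lives on round circles contained in $\Lambda$. By a theorem of Lee--Oh \cite{LO}, which rests on Ratner's theory, these circles lie in countably many spheres. The idea of locating such an obstruction by unipotent rigidity appears for compact manifolds in Kim--Miller \cite{KM}. Finally, a sphere seen from a point outside it is curved, and the Fourier decay estimates of Wolff \cite{Wo} and Luc\`a--Rogers \cite{LR} allow us to show that the spheres carry no mass.

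\section{Generalities}

Throughout, $s=\sigma+it$. We write $F(r)$ for the closed $r$-neighbourhood of a set $F\subset\rr^n$, and $|F|$ for its Lebesgue measure. The bracket $\cjg\cdot,\cdot\cjd$ is the bilinear distributional pairing.

\subsection{Eisenstein series and the resolvent}
We use the following standard facts, see \cite{MM,PP} and \cite[\S2]{GN}. The resolvent and the Eisenstein series extend meromorphically to $\cc$, the resolvent has no non-real pole in $\sigma\geq n/2$, and
\begin{equation}\label{green}
R_X(s;m,m')-R_X(n-s;m,m')=c(s)\int_{\mc B}E_X(s;m,\xi)E_X(n-s;m',\xi)\,d\xi .
\end{equation}
Here $\mc B\Subset\Omega$ is a fundamental domain, and $c(s)$ is a quotient of Gamma functions which is holomorphic off the real axis and $\mc O(|t|^{n-1})$ in vertical strips. A change of model of $\hh^{n+1}$, or of boundary defining function, multiplies $E_X$ by $b(\xi)^s$ with $b$ smooth and positive. This does not affect our statements.

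It suffices to let $\xi$ vary in a closed ball $D\subset\Omega$ so small that $\Gamma D\neq\Omega$. We work in the half-space model, with $\infty\in\Omega\setminus\Gamma D$ and base point $o=(0,1)$. Then $\Lambda\cup\Gamma D$ is a compact subset of $\rr^n$. For $m=(w,u)\in\rr^n\times\rr^+$ we have
\[
P(m,x)=\frac{u}{u^2+|w-x|^2},\qquad P(\gamma m,\gamma x)\,|\gamma'(x)|=P(m,x),
\]
where $|\gamma'|$ is the conformal factor of $\gamma$.

\subsection{The group and its limit set}
Set $\rho_\gamma=e^{-d(o,\gamma o)}$. For $\gamma\neq\Id$, set $p_\gamma=\gamma^{-1}\infty$. These points form a bounded set at positive distance from $D$, and
\begin{equation}\label{mob}
|\gamma'(x)|=\frac{c_\gamma}{|x-p_\gamma|^2},\qquad |\gamma x-\gamma y|^2=|\gamma'(x)||\gamma'(y)||x-y|^2 .
\end{equation}
The height of $\gamma o$ is $c_\gamma/(1+|p_\gamma|^2)$ and $\Gamma o$ is bounded in $\rr^{n+1}$, so $c_\gamma\asymp\rho_\gamma$. For $\xi\in D$ and $\gamma\neq\gamma_1$ we have
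\begin{equation}\label{orbit}
|\gamma'(\xi)|\asymp\dist(\gamma\xi,\Lambda)\asymp\rho_\gamma,\qquad |\gamma\xi-\gamma_1\xi|\geq c\max(\rho_\gamma,\rho_{\gamma_1}).
\end{equation}
Indeed, a ball of fixed small radius about $\xi$ is disjoint from $\Lambda$ and from its own translates, and its image by $\gamma$ contains $B(\gamma\xi,c\rho_\gamma)$. This gives the lower bounds. For the upper bound on the distance, apply \eqref{mob} to $\xi$ and a point $y\in\Lambda$ with $|y-p_\gamma|\geq c$. The same argument with $\infty$ in place of $\xi$ shows that, for distinct $\gamma,\gamma_1\neq\Id$ and any round sphere $S\subset\Lambda$,
\begin{equation}\label{poles}
|p_\gamma-p_{\gamma_1}|\geq c\rho_\gamma,\qquad \dist(p_\gamma,S)\leq C_S\,\rho_\gamma\ \text{ if }\gamma S=S.
\end{equation}
The Patterson--Sullivan measure is Ahlfors regular of dimension $\delta<n$, see \cite{Su}. Together with \eqref{orbit} this gives
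\begin{equation}\label{vol}
|\Lambda(r)\cap B(x,l)|\leq Cr^{n-\delta}l^\delta\quad(0<r\leq l),\qquad
\sharp\{\gamma;\ r<\rho_\gamma\leq2r\}\leq Cr^{-\delta}.
\end{equation}

A round sphere $S\subset\Lambda$ of dimension $k\geq1$ is called \emph{periodic} if its stabilizer $\Gamma_S$ in $\Gamma$ acts co-compactly on the totally geodesic subspace bounded by $S$. Then $k\leq n-1$, because $\Omega\neq\emptyset$.

\begin{lemma}\label{spheres}
There are at most countably many periodic spheres, and every round circle contained in $\Lambda$ lies in one of them. If $S\neq\Lambda$ is periodic of dimension $k$, then $k<\delta$.
\end{lemma}
\begin{proof}
A periodic sphere is the limit set of a finitely generated subgroup of $\Gamma$, which gives countability.

Lee and Oh \cite{LO} prove the following. In a geometrically finite hyperbolic manifold, the closure of a complete immersed totally geodesic submanifold of dimension at least $2$ contained in the convex core is an immersed totally geodesic submanifold of finite volume. (For $3$-manifolds see also \cite[Theorem 1.5]{BeOh}.) We apply this to the plane bounded by a circle in $\Lambda$. The closure of its image is compact since $\Gamma$ has no parabolic element. The plane is contained in one of the countably many lifts of this closure, and the boundary of that lift is a periodic sphere.

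If $S\neq\Lambda$, a small ball $B$ about a point of $\Lambda\setminus S$ has disjoint translates under $\Gamma_S$. By \eqref{mob}, the Patterson--Sullivan measure of $\gamma B$ is at least $c\rho_\gamma^\delta$. Thus $\sum_{\gamma\in\Gamma_S}\rho_\gamma^\delta<\infty$, whereas this series diverges at the exponent $k$.
\end{proof}

\begin{lemma}\label{zoom}
Let $(\Gamma_0,\Lambda_0)$ be either $(\Gamma,\Lambda)$, or $(\Gamma_S,S)$ with $S$ periodic. There is $c_0>0$ with the following property. For $x_0\in\Lambda_0$ and $0<\rho<1$, there is $\gamma\in\Gamma_0$ with $d(\gamma o,(x_0,\rho))\leq C$, and hence $\rho_\gamma\asymp\rho$, such that whenever $\gamma z\in B(x_0,4\rho)\cap\Lambda(c_0\rho)$,
\[
|z|\leq C,\qquad|\gamma'(z)|\asymp\rho,\qquad|\pl^\alpha\gamma(z)|\leq C_\alpha\rho\quad(|\alpha|\geq1),
\]
and $\dist(z,F)\asymp\dist(\gamma z,F)/\rho$ for $F=\Lambda$ and $F=\Lambda_0$.
\end{lemma}
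\begin{proof}
The point $(x_0,\rho)$ is at bounded distance from the convex hull of $\Lambda_0$, on which $\Gamma_0$ acts co-compactly. This provides $\gamma$, and $\gamma=x_0+\rho\tilde\gamma$ with $\tilde\gamma$ in a fixed compact set of M\"obius maps. These maps are uniformly bi-Lipschitz for the chordal metric, and $\tilde\gamma F=(F-x_0)/\rho$. So the chordal distance from $z$ to $F$ is comparable to $\dist(\gamma z,F)/\rho$. For $c_0$ small this keeps $z$ away from $\infty$. As $z$ and $\tilde\gamma z$ are both bounded, the other estimates follow by compactness.
\end{proof}

\subsection{Eisenstein series as distributions on the boundary}
For $r>0$ define
\[
\|\phi\|_{q,r}^2=\sum_{|\alpha|\leq q}\|(r\pl)^\alpha\phi\|^2_{L^2(\rr^n)}.
\]
By the Sobolev inequality, if $Y$ is a $cr$-separated set then
\begin{equation}\label{sob}
\sum_{x\in Y}|\phi(x)|^2\leq Cr^{-n}\|\phi\|_{n,r}^2 .
\end{equation}
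We fix an integer $M\geq2n+1$. If $n\geq2$, we also require $\kappa(M-n)\geq n+1$, where $\kappa=\kappa(n,\delta)>0$ is the constant of Lemma \ref{restr} below.

Let $U_s(\gamma)\phi=|\gamma'|^s\,\phi\circ\gamma$. A compactly supported distribution $T$ on $\rr^n$ is called \emph{$s$-conformal} if $\cjg T,U_s(\gamma)\phi\cjd=\cjg T,\phi\cjd$ for all $\gamma\in\Gamma$ and $\phi\in C_0^\infty(\rr^n)$. For $\sigma>\delta$, the finite measure
\[
T_s=\sum_{\gamma\in\Gamma}|\gamma'(\xi)|^s\dirac_{\gamma\xi}
\]
is $s$-conformal, and
\begin{equation}\label{poisson}
E_X(s;m,\xi)=\cjg T_s,P(m,\cdot)^s\cjd .
\end{equation}

For $\rho$ small, choose $\mc O(\rho^{-n})$ smooth functions $0\leq\chi_j\leq1$, supported in $B(x_j,\rho)\cap\Lambda(c_0\rho)$ with $x_j\in\Lambda$, whose sum is $1$ near $\Lambda$. Let $\gamma_j$ be given by Lemma \ref{zoom}, and set
\[
L_s\phi=\sum_jU_s(\gamma_j)(\chi_j\phi).
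\]
We fix $\rho$ so small that $|\gamma_j'|\leq1/2$ on $\gamma_j^{-1}(\supp\chi_j)$ and that, for $\sigma\geq0$ and $0<h\leq1$,
\begin{equation}\label{LY}
\|L_s\phi\|_{M,h}\leq\tfrac14\|\phi\|_{M,h}+C(1+h|s|)^M\|\chi\phi\|_{M-1,h},
\end{equation}
where $\chi\in C_0^\infty(\rr^n)$ equals $1$ near the supports of the $\chi_j$. This is possible because the terms in which $M$ derivatives fall on $\phi$ contribute at most $C_M\rho^{-n}\rho^{M-n/2}\|\phi\|_{M,h}$.

The following continuation result is known \cite{BuOl}. We include a proof because we need the Sobolev order.

\begin{lemma}\label{mero}
The family $T_s$ extends meromorphically to $\sigma>0$ with values in $H^{-M}(\rr^n)$.
\end{lemma}
\begin{proof}
By \eqref{LY} with $h=1$ and the Rellich theorem, $1-L_s$ is semi-Fredholm on $H^M$. It is holomorphic in $s$, and it is invertible for large real $s$ since then $\|L_s\|\leq Cs^M2^{-s}$. So its index is $0$ and its inverse is meromorphic. For $\sigma>\delta$, conformality gives
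\[
\cjg T_s,(1-L_s)\phi\cjd=\Big\cjg T_s,\Big(1-\sum_j\chi_j\Big)\phi\Big\cjd .
\]
The right hand side is a finite sum, and is entire in $s$.
\end{proof}

Conformality, formula \eqref{poisson}, and the expression of $T_s$ on $\rr^n\setminus\Lambda$ all persist by analytic continuation.

From now on $t>1$, $h=1/t$ and $|\sigma-n/2|\leq1/4$, and $\|\cdot\|_*$ is the norm dual to $\|\cdot\|_{M,h}$. Consider an $s$-conformal $T\in H^{-M}$ such that, for some $\varepsilon\in\cc$ and $\xi\in D$,
\begin{equation}\label{data}
T=\varepsilon\sum_{\gamma\in\Gamma}|\gamma'(\xi)|^s\dirac_{\gamma\xi}\quad\text{on }\rr^n\setminus\Lambda .
\end{equation}
Letting $r$ run over $h,2h,4h,\dots$, we write
\[
T=V+\sum_rW_r,\qquad W_r=\varepsilon\sum_{r<\rho_\gamma\leq2r}|\gamma'(\xi)|^s\dirac_{\gamma\xi},\qquad\theta=|\varepsilon|h^{\sigma-(n+\delta)/2},
\]
and we call $V$ the \emph{tail} of $T$. By \eqref{orbit}, \eqref{vol} and \eqref{sob}, there is $C_0\geq1$ such that
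\begin{equation}\label{blocks}
\supp V\subset\Lambda(C_0h),\qquad\dist(\cdot,\Lambda)\asymp r\text{ on }\supp W_r,\qquad\|W_r\|_*\leq C\theta(r/h)^{\sigma-\delta/2}.
\end{equation}
The main estimate says that the whole tail obeys the same bound as the last block $W_h$.

\begin{prop}\label{key}
There exist $\beta,t_0,C>0$ such that, if $|\sigma-n/2|\leq\beta$ and $t\geq t_0$, then every $s$-conformal $T\in H^{-M}$ satisfying \eqref{data} has $\|V\|_*\leq C\theta$.
\end{prop}

In particular, $T_s$ has no pole in this region. Indeed, the leading Laurent coefficient at a pole would be a non-zero conformal distribution satisfying \eqref{data} with $\varepsilon=0$, so that $\theta=0$.

\section{Proof of equidistribution of Eisenstein series}

In this section we assume Proposition \ref{key}.

\subsection{A local sesquilinear form}
Let $A$ be as in Theorem \ref{main2}. By a partition of unity, there is a compactly supported operator $\tilde A$ of order $0$ on $\hh^{n+1}$ such that $(Au,u)_{L^2(X)}=(\tilde Au,u)_{L^2(\hh^{n+1})}$ for all smooth $\Gamma$-invariant $u$. The translates under $\Gamma$ of its principal symbol $\tilde a$ sum to the lift of $a$. If $A$ is a multiplication operator, so is $\tilde A$. Set
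\[
K(x,x')=\big(\tilde AP(\cdot,x)^s,P(\cdot,x')^s\big)_{L^2(\hh^{n+1})},\qquad Q(T,T')=\cjg T\otimes\overline{T'},K\cjd .
\]
By \eqref{poisson}, we have $(AE_X,E_X)_{L^2(X)}=Q(T_s,T_s)$.

\begin{lemma}\label{local}
For $x,x'$ in a bounded set and all $N,\alpha,\alpha'$,
\begin{equation}\label{kernel}
|(h\pl_x)^\alpha(h\pl_{x'})^{\alpha'}K(x,x')|\leq C(1+|x-x'|/h)^{-N}.
\end{equation}
If $T,T'$ are supported in a fixed bounded set, and their supports are at distance $d$, then
\begin{equation}\label{Q}
|Q(T,T')|\leq Ch^n(1+d/h)^{-N}\|T\|_*\|T'\|_* .
\end{equation}
For $\sigma=n/2$ we also have
\begin{equation}\label{diag}
K(x,x)=\int\tilde a\big(m,d_m\log P(m,x)\big)P(m,x)^n\,dv(m)+\mc O(h),
\end{equation}
with no remainder if $A$ is a multiplication operator.
\end{lemma}
\begin{proof}
The map $x\mapsto d_m\log P(m,x)$ is a diffeomorphism from the boundary onto the unit cosphere at $m$. By stationary phase,
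\[
\tilde A\big(P(\cdot,x)^s\big)(m)=P(m,x)^{it}\,b(m,x;h),
\]
where $b$ is compactly supported in $m$, bounded in $C^\infty$, and equal to $\tilde a(m,d_m\log P)P^\sigma+\mc O(h)$. This gives \eqref{diag}.

The phase $\log P(m,x)-\log P(m,x')$ has $m$-gradient of size $\asymp|x-x'|$, and all its $m$-derivatives are $\mc O(|x-x'|)$. Integration by parts then gives \eqref{kernel}.

Finally, write $T=\sum_{|\alpha|\leq M}(h\pl)^\alpha f_\alpha$ with $\|f_\alpha\|_{L^2}\leq C\|T\|_*$. After inserting a cutoff, we may take $f_\alpha$ supported within $h$ of $\supp T$. Doing the same for $T'$, we get \eqref{Q} from \eqref{kernel} and Schur's test.
\end{proof}

\subsection{Equidistribution on $X$ and in phase space}
\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Take $\sigma=n/2$ and $T=T_s$, so that $\theta=h^{-\delta/2}$. By Proposition \ref{key}, \eqref{blocks} and \eqref{Q} with $N=n$,
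\[
|Q(V,V)|+\sum_r\big(|Q(V,W_r)|+|Q(W_r,V)|\big)\leq Ch^{n-\delta}\sum_r(r/h)^{\frac{n-\delta}2-n}\leq Ch^{n-\delta}.
\]
It remains to study
\[
\sum_{\rho_\gamma,\rho_{\gamma_1}>h}|\gamma'(\xi)|^s\,|\gamma_1'(\xi)|^{\bar s}\,K(\gamma\xi,\gamma_1\xi).
\]
By \eqref{orbit} and \eqref{kernel}, a term with $\gamma\neq\gamma_1$ and $\rho_{\gamma_1}\leq\rho_\gamma$ is bounded by
\[
C\rho_\gamma^n\,(h/\rho_\gamma)^{n+1}\,(1+|\gamma\xi-\gamma_1\xi|/h)^{-n-1}.
\]
The points $\gamma_1\xi$ are $ch$-separated, so the sum of the last factor over $\gamma_1$ is bounded. By symmetry and \eqref{vol}, the off-diagonal terms contribute at most
\[
Ch^{n+1}\sum_{\rho_\gamma>h}\rho_\gamma^{-1}\leq Ch^{n-\delta}.
\]
The diagonal sum can be extended to all of $\Gamma$ at the cost $C\sum_{\rho_\gamma\leq h}\rho_\gamma^n\leq Ch^{n-\delta}$. Hence
\[
(AE_X,E_X)_{L^2(X)}=\sum_{\gamma\in\Gamma}|\gamma'(\xi)|^nK(\gamma\xi,\gamma\xi)+\mc O(h^{n-\delta}).
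\]
Insert \eqref{diag} and change $m$ into $\gamma m$ in the term indexed by $\gamma$. The sum becomes \eqref{muxi} up to $\mc O(h)$, which proves Theorem \ref{main2}. For a multiplication operator the $\mc O(h)$ is absent, and \eqref{muxi} equals $\int_Xa\,E_X(n;\cdot,\xi)\,dv$. This proves Theorem \ref{main1}.
\end{proof}

\section{Estimate of the tail}

Suppose that Proposition \ref{key} is false. After multiplying by constants, we obtain a sequence of data $(s,\xi,\varepsilon,T)$ such that
\[
h\to0,\qquad\sigma\to n/2,\qquad\|V\|_*=1,\qquad\theta\to0 .
\]
All limits below are taken along this sequence, whose index we omit.

\subsection{A limit measure}
The tails are bounded in the semi-classical Sobolev space of order $-M$. After extraction, they have a semi-classical measure $\nu$, see \cite[Chapter 5]{Zw}. This is a positive measure on $\Lambda\times\rr^n$ with $\int(1+|\eta|)^{-2M}d\nu<\infty$. For $f,\psi\in C_0^\infty(\rr^n)$, $z\in\rr^n$ and $\psi_h=h^{-n}\psi(\cdot/h)$, it satisfies
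\begin{equation}\label{defect}
\int f(x)\,(\psi_h*V)(x+hz)\,\overline{(\psi_h*V)(x)}\,dx\longrightarrow\int f(x)e^{iz\cdot\eta}|\hat\psi(\eta)|^2\,d\nu(x,\eta).
\end{equation}
We identify $(x,\eta)$ with a pair $(x,y)$ of distinct points of $\rr^n\cup\{\infty\}$ through
\[
\eta=\eta_x(y):=\nabla_x\log|x-y|^2=\frac{2(x-y)}{|x-y|^2}.
\]
Note that $\eta_x$ is a M\"obius map which sends $x$ to $\infty$.

\begin{lemma}\label{invariant}
The measure $\nu$ is non-zero, and it is invariant under $(x,y)\mapsto(\gamma x,\gamma y)$ for all $\gamma\in\Gamma$.
\end{lemma}
\begin{proof}
Fix $\gamma$. Since $T$ is conformal, $\cjg V,U_s(\gamma)\phi-\phi\cjd$ is a sum of terms $\pm\varepsilon|\gamma_1'(\xi)|^s\phi(\gamma_1\xi)$. The sum runs over those $\gamma_1$ for which exactly one of $\rho_{\gamma_1}$ and $\rho_{\gamma^{-1}\gamma_1}$ exceeds $h$. These satisfy $\rho_{\gamma_1}\asymp h$, so as in \eqref{blocks},
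\begin{equation}\label{almost}
|\cjg V,U_s(\gamma)\phi-\phi\cjd|\leq C_\gamma\theta\|\phi\|_{M,h}.
\end{equation}
Near $\Lambda$, this says that
\[
|\gamma'|^{\frac n2-\sigma}\,e^{-\frac ih\log|\gamma'|}\,|\gamma'|^{\frac n2}\,V\circ\gamma=V+o(1)
\]
in the norm $\|\cdot\|_*$, and the first factor tends to $1$ in $C^\infty$. Hence $\nu$ is invariant under $(x,\eta)\mapsto(\gamma x,\tilde\eta)$, where $\eta=D\gamma(x)^T\tilde\eta-\nabla\log|\gamma'|(x)$. Taking the logarithmic derivative in $x$ of the second identity in \eqref{mob}, we see that this map is $(x,y)\mapsto(\gamma x,\gamma y)$.

Next let $\|\phi\|_{M,h}=1$, and let $\phi_R$ be the part of $\phi$ with frequencies larger than $R/h$. Then $\|\chi\phi_R\|_{M-1,h}\leq C/R$. For $h$ small, $\sum\chi_j=1$ near $\supp V$. So \eqref{almost} and \eqref{LY} give, for $R$ large and fixed,
\[
|\cjg V,\phi_R\cjd|\leq|\cjg V,L_s\phi_R\cjd|+C\theta\leq\tfrac12+o(1).
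\]
As $\|V\|_*=1$, the part of $V$ with frequencies at most $R/h$ has $L^2$ norm at least $\frac12-o(1)$. Since $V$ is supported in a fixed compact set, $\nu\neq0$.
\end{proof}

\subsection{Concentration on circles}
We begin with a uniqueness lemma. In dimension one it is a form of Beurling's gap theorem \cite[Chapter VII]{Ko}. The proof adapts the Holmgren--H\"ormander--Kashiwara argument on the conormal directions of a support, see \cite[\S\S8.5, 9.6]{Ho}. Here we use that argument along a single sequence of frequency scales.

\begin{lemma}\label{gap}
Let $\varpi$ be a non-zero finite complex measure on $\rr^n$, and suppose that $F(z)=\int e^{iz\cdot\eta}d\varpi(\eta)$ vanishes on a ball. Then there is a unit vector $\zeta$ such that
\[
\dist(\lambda\zeta,\supp\varpi)=o(|\lambda|)\qquad\text{as }\lambda\to\pm\infty.
\]
\end{lemma}
\begin{proof}
Enlarge the ball until it touches $\supp F$. After a translation and a dilation in $z$, we have $0\in\supp F$ and $F=0$ on $B(-\zeta,1)$, with $|\zeta|=1$. Thus $q(z)=|z|^2+2z\cdot\zeta$ is non-negative on $\supp F$. For $\omega\in\rr^n$ and $\rea(a),\rea(b)>0$, set
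\[
G(a,b)=\int F(z)\,e^{-|z|^2-iz\cdot\omega}\,e^{-a|z|^2-bq(z)}\,dz .
\]
This function is holomorphic. Multiplying $\varpi$ by a constant, we may assume that $|G|\leq1$ for all $\omega$. Computing the Gaussian integral gives
\begin{equation}\label{gauss}
G(a,b)=\Big(\frac{\pi}{1+a+b}\Big)^{n/2}\int\exp\Big(-\frac{(\eta-\omega+2ib\zeta)^2}{4(1+a+b)}\Big)d\varpi(\eta).
\end{equation}

Suppose that the conclusion fails for this $\zeta$. Then, for one choice of sign, there are $\lambda_j\to+\infty$ with $\dist(\pm2\lambda_j\zeta,\supp\varpi)\geq c\lambda_j$. For small $\epsilon>0$ and $\rea(a_0)>0$, define
\[
D_{a_0}=\{a;\ |a-a_0|\leq\epsilon|a+\bar a_0|\},\qquad u_{a_0}(a)=\min\Big(1,\frac{1}{|\log\epsilon|}\log\Big|\frac{a+\bar a_0}{a-a_0}\Big|\Big).
\]
Put $b_0=\epsilon\pm i$, and let $a\in\lambda_jD_1$, $b\in\lambda_jD_{b_0}$. For $j$ large, depending on $\omega$, we have
\[
1+a+b=\lambda_j(1\pm i+\mc O(\epsilon)),\qquad\eta-\omega+2ib\zeta=\eta\mp2\lambda_j\zeta+\mc O(\epsilon\lambda_j).
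\]
We fix $\epsilon$ small in terms of $c$. Then \eqref{gauss} gives $\log|G(a,b)|\leq-c_1\lambda_j$ for such $a,b$. Here and below, the constants $c_1,c_2,c_3>0$ do not depend on $\omega$.

The function $u_{a_0}$ is the harmonic measure of $D_{a_0}$ in the right half-plane. So a holomorphic function bounded by $1$ in that half-plane, and by $e^{-N}$ on $\lambda D_{a_0}$, is bounded everywhere by $\exp(-Nu_{a_0}(\cdot/\lambda))$. We apply this first in the variable $b$. Since $u_{b_0}$ is bounded below on $D_1$, we get $\log|G(a,a)|\leq-c_2\lambda_j$ for $a\in\lambda_jD_1$. We apply it again to $a\mapsto G(a,a)$, and obtain for all $\rea(a)>0$
\[
\log|G(a,a)|\leq-c_2\lim_{j\to\infty}\lambda_ju_1(a/\lambda_j)=-c_3\rea(a).
\]

Now $G(a,a)$ is the Laplace transform of the image of the measure $Fe^{-|z|^2-iz\cdot\omega}dz$ under $z\mapsto|z|^2+q(z)$. By the Paley--Wiener theorem, this image vanishes on $(-\infty,c_3)$. Therefore
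\[
\int_{|z|^2+q(z)<c_3}F(z)e^{-|z|^2}e^{-iz\cdot\omega}\,dz=0\qquad\text{for all }\omega .
\]
So $F=0$ near $0$, which is a contradiction.
\end{proof}

We disintegrate $\nu=\int\nu_x\,d\bar\nu(x)$, where $\bar\nu$ is a finite measure on $\Lambda$ and $\int(1+|\eta|)^{-2M}d\nu_x=1$. We also fix $\psi\in C_0^\infty(B(0,\frac12))$ such that $\hat\psi$ has no real zero.

\begin{lemma}\label{circles}
For $\nu$-almost every $(x,y)$, the limit set contains a round circle through $x$ and $y$.
\end{lemma}
\begin{proof}
\emph{Recurrence.} View $(x,y)$ as the geodesic going from $y$ to $x$. By Lemma \ref{invariant}, the product of $\nu$ with arc length descends to a Radon measure on $SX$ which is invariant under the geodesic flow $g_\tau$. Consider the vectors with forward endpoint in $\Lambda$ that are based within a given distance of the convex core. They form a compact set, which $g_\tau$ maps into itself for $\tau\geq0$, and these sets exhaust the measure.

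By Poincar\'e recurrence, for $\nu$-almost every $(x,y)$ there are a unit vector $v$ tangent to this geodesic, times $\tau_j\to+\infty$ and $\gamma_j\in\Gamma$ such that
\begin{equation}\label{rec}
\gamma_j\,g_{\tau_j}v\to v .
\end{equation}
The base point of $\gamma_jv=g_{-\tau_j}(\gamma_jg_{\tau_j}v)$ then tends to $y$, so $y\in\Lambda$. Thus, for almost every $x$, the measure $\nu_x$ is supported in the closed set $\Sigma_x=\eta_x(\Lambda\setminus\{x\})$.

\emph{Holes.} By \eqref{vol}, there is $R$ such that every ball of radius $Rh$ contains a point outside $\Lambda((C_0+2)h)$. Let $z_1,\dots,z_N$ be $1$-dense in $B(0,R)$. For every $x\in\rr^n$, one of the balls $B(x-hz_j,h)$ is then disjoint from $\supp V$. So if $\psi^j\in C_0^\infty(B(z_j,1))$ are arbitrary, at each point at least one of the functions $\psi^j_h*V$ vanishes. Hence, pointwise,
\[
|\psi_h*V|^2\leq\sum_{j=1}^N|(\psi-\psi^j)_h*V|^2 .
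\]
We integrate against $f\geq0$ and use \eqref{defect}. For almost every $x$ we get
\[
0<\int|\hat\psi|^2d\nu_x\leq\sum_{j=1}^N\int|\hat\psi-\widehat{\psi^j}|^2d\nu_x ,
\]
and by separability this holds for all choices of the $\psi^j$ at once.

Consequently, for some $j$, the Fourier transforms of the functions in $C_0^\infty(B(z_j,1))$ are not dense in $L^2(\nu_x)$. Let $u\in L^2(\nu_x)$ be non-zero and orthogonal to all of them. Then $\varpi=\hat\psi\,\bar u\,\nu_x$ is a non-zero finite measure, and $\int e^{-iz\cdot\eta}d\varpi=0$ for $z\in B(z_j,\frac12)$. By Lemma \ref{gap}, there is a unit vector $\zeta$ with $\dist(\lambda\zeta,\Sigma_x)=o(|\lambda|)$ as $\lambda\to\pm\infty$.

\emph{Conclusion.} Take $(x,y)$ for which this property and \eqref{rec} both hold, and conjugate $\Gamma$ by the M\"obius map $\eta_x-\eta_x(y)$. Now $x=\infty$, $y=0$, and $\dist(\lambda\zeta,\Lambda)=o(|\lambda|)$. Moreover $g_{\tau_j}v=d_jv$, where $d_j$ is the dilation by $e^{\tau_j}$. By \eqref{rec}, a subsequence of $\gamma_jd_j$ converges to an isometry fixing $v$, that is, to an orthogonal map $O$ of $\rr^n$.

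For each $\lambda\in\rr$ there are points $w_j\in\Lambda$ with $d_j^{-1}w_j\to\lambda\zeta$. Hence $\lambda O\zeta=\lim\gamma_jw_j$ belongs to $\Lambda$. So $\Lambda$ contains the circle $\rr O\zeta\cup\{\infty\}$.
\end{proof}

If $\Lambda$ contains no circle, and in particular if $n=1$, we have reached a contradiction. From now on $n\geq2$.

\subsection{Oscillatory sums over a sphere}
Fix $\delta'$ with $\max(\delta,n-1)<\delta'<n$. We use the following theorem, due to Wolff \cite{Wo} for $n=2$ and to Luc\`a--Rogers \cite{LR} for $n\geq3$. There is $b>\delta'-1$ such that every positive measure $\varpi$ on the unit ball of $\rr^n$ satisfies, for $R>1$,
\begin{equation}\label{WLR}
\int_{S^{n-1}}|\hat\varpi(R\omega)|^2d\omega\leq CR^{-b}\,\varpi(\rr^n)\,\sup_{z,\,l>0}\frac{\varpi(B(z,l))}{l^{\delta'}} .
\end{equation}

\begin{lemma}\label{restr}
There is $\kappa\in(0,\frac12]$, depending only on $n$ and $\delta'$, with the following property. Let $R$ be large and $N\geq1$, and let $Y\subset B(0,R)$ satisfy $|Y\cap B(z,l)|\leq Nl^{\delta'}$ for all $z,l$. If $\hat f$ is supported within $R^{\kappa-1}$ of a hypersphere of radius $\asymp1$, then
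\[
\|f\|_{L^2(Y)}^2\leq CNR^{-\kappa}\|f\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
By modulation, we may assume that the hypersphere is centred at $0$. Let $u\geq0$ be supported in $Y$. Rescaling \eqref{WLR} gives, for $\lambda\asymp1$,
\[
\int_{|\eta|=\lambda}|\hat u|^2\leq CNR^{\delta'-b}\|u\|_{L^1}\|u\|_{L^\infty}.
\]
Suppose $\|u\|_{L^2}=1$. We apply this bound to each of the $\mc O(\log R)$ dyadic level sets of $u$ between $R^{-n}$ and $1$. The rest of $u$ has bounded $L^1$ norm. Since $\delta'-b<1$, for $\kappa$ small we get
\[
\int_{|\eta|=\lambda}|\hat u|^2\leq CNR^{1-2\kappa}\|u\|_{L^2}^2 .
\]
This extends by linearity to complex $u$. We integrate over an interval of values of $\lambda$ of length $2R^{\kappa-1}$, and conclude by duality.
\end{proof}

Fix a periodic sphere $S$ of dimension $k$. From now on, constants may depend on $S$. Let $h\leq\rho$ with $\rho$ small, and put $\ell=h/\rho$. Let $p_j$ be $c\rho$-separated points of $S(C\rho)$, and let $a_j$ be smooth functions supported in $\{|x|\leq C,\ \dist(x,S)\geq c\}$. We consider
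\begin{equation}\label{Phi}
\Phi(x)=\sum_j|x-p_j|^{-2i/h}a_j(x),\qquad\mc A_q^2=\sum_j\|a_j\|_{q,\ell}^2 .
\end{equation}

\begin{lemma}\label{sums}
The function $\Phi$ satisfies the following bounds.
\begin{enumerate}
\item[(i)] $\|\Phi\|_{L^2}\leq C\mc A_{n+1}$.
\item[(ii)] If $r\geq h$ and $\supp W\subset\Lambda(r)$, then $|\cjg W,\Phi\cjd|\leq C(r/h)^{n/2}\rho^{\kappa/4}\mc A_M\|W\|_*$.
\item[(iii)] If $h\leq r\leq C\ell$ and $Y$ is $cr$-separated, then $\sum_{x\in Y}|\Phi(x)|^2\leq C(r/h)^kr^{-n}\mc A_M^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) On the supports of the amplitudes, the phase $\log|x-p_j|-\log|x-p_l|$ has gradient of size $\asymp|p_j-p_l|$, and all its derivatives are $\mc O(|p_j-p_l|)$. Each integration by parts thus gains a factor $h/(\ell|p_j-p_l|)=\rho/|p_j-p_l|$. The inner product of the terms $j$ and $l$ is therefore at most
\[
C(1+|p_j-p_l|/\rho)^{-n-1}\|a_j\|_{n+1,\ell}\|a_l\|_{n+1,\ell},
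\]
and Schur's test applies.

(ii) Let $q=M-n$. We first show that
\begin{equation}\label{L2}
\|\Phi\|_{L^2(\Lambda(2r))}\leq C(r/h)^{n/2}\rho^{\kappa/4}\mc A_q .
\end{equation}
Set $R=\rho^{-1/2}$, so that $hR^2\leq1$ and $hR\leq\ell$. Take a smooth partition of unity $\chi_B$ adapted to boundedly overlapping balls $B=B(x_0,Rh)$. For a ball which meets $\supp\Phi$, write
\[
f(z):=(\chi_B\Phi)(x_0+hz)=\sum_je^{-i\eta_{x_0}(p_j)\cdot z}f_j(z).
\]
We have absorbed into $f_j$ the non-linear part of the phase. Its derivatives $(R\pl_z)^\alpha$ with $|\alpha|\geq1$ are $\mc O(hR^2)$ on $|z|\leq R$. Hence
\begin{equation}\label{pieces}
h^n\sum_B\sum_j\|f_j\|_{q,R}^2\leq C\mc A_q^2 .
\end{equation}

The point $x_0$ is bounded and stays away from $S$. So $-\eta_{x_0}(S)$ is a round sphere of radius $\asymp1$, and it lies in a hypersphere $\Theta$ of the same radius. The frequencies $-\eta_{x_0}(p_j)$ are within $CR^{-2}$ of $\Theta$. Split $f=f'+f''$, where $\widehat{f'}$ is the restriction of $\hat f$ to $\Theta(R^{\kappa-1})$. There are $\mc O(R^{2n})$ indices $j$, and $\kappa q\geq n+1$, so
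\[
\|f''\|_{L^2}\leq CR^{-\kappa q}\sum_j\|f_j\|_{q,R}\leq CR^{-1}\Big(\sum_j\|f_j\|_{q,R}^2\Big)^{1/2}.
\]
By \eqref{vol}, the set $Y=\{|z|<R;\ x_0+hz\in\Lambda(2r)\}$ satisfies the hypothesis of Lemma \ref{restr} with $N=C(r/h)^n$. Thus
\[
\|f'\|_{L^2(Y)}\leq C(r/h)^{n/2}R^{-\kappa/2}\|f\|_{L^2}.
\]
Summing the squares over $B$, and using (i) and \eqref{pieces}, we obtain \eqref{L2}.

Inserting a cutoff to $\Lambda(2r)$, we have
\[
|\cjg W,\Phi\cjd|\leq C\|W\|_*\sum_{|\alpha|\leq M}\|(h\pl)^\alpha\Phi\|_{L^2(\Lambda(2r))}.
\]
Each $(h\pl)^\alpha\Phi$ is a sum over $\alpha'\leq\alpha$ of functions of the form \eqref{Phi}. Their amplitudes are $\rho^{|\alpha'|}b_j\,(\ell\pl)^{\alpha'}a_j$, with $b_j$ bounded in $C^\infty$. When $|\alpha'|\leq n$ we apply \eqref{L2}. When $|\alpha'|>n$, the Cauchy--Schwarz inequality in $j$ gives the bound $C\rho^{n+1}\rho^{-n/2}\mc A_M$. This proves (ii).

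(iii) Since $\rho\leq Ch/r$, the points $p_j$ can be divided into $\mc O((r/h)^k)$ groups $J$ of diameter $\mc O(h/r)$. Let $p$ be a point of the group $J$, and set
\[
\Psi_J=|x-p|^{2i/h}\sum_{j\in J}|x-p_j|^{-2i/h}a_j .
\]
All derivatives of the phases $\frac2h\log(|x-p|/|x-p_j|)$ are $\mc O(1/r)$, and $r\leq C\ell$. Applying (i) to $|x-p|^{-2i/h}(r\pl)^\alpha\Psi_J$ for $|\alpha|\leq n$, we get
\[
\|\Psi_J\|_{n,r}^2\leq C\sum_{j\in J}\|a_j\|_{2n+1,\ell}^2 .
\]
As $|\Phi|^2\leq C(r/h)^k\sum_J|\Psi_J|^2$, the claim follows from \eqref{sob}.
\end{proof}

\subsection{Periodic spheres carry no mass}
We first bound $T$ near $S$, at all distances larger than a constant times $h$.

\begin{lemma}\label{shell}
There are $R_0>2(C_0+2)$ and $\rho_0,c_1,C>0$ such that the following holds far enough along the sequence. If $R_0h\leq\rho\leq\rho_0$ and $\phi\in C_0^\infty(\rr^n)$ is supported in
\[
\Lambda((C_0+2)h)\cap\{\rho/2\leq\dist(\cdot,S)\leq3\rho\},
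\]
then $|\cjg T,\phi\cjd|\leq C\rho^{c_1}\|\phi\|_{M,h}$.
\end{lemma}
\begin{proof}
If $S=\Lambda$, this set is empty. So we may assume that $k<\delta$, by Lemma \ref{spheres}.

Take $R_0\geq(C_0+2)/c_0$, with $c_0$ given by Lemma \ref{zoom} for $(\Gamma_S,S)$. Let $x_j$ be a maximal $\rho/2$-separated subset of $S$, and let $\gamma_j\in\Gamma_S$ be the corresponding elements. A smooth partition of unity gives $\phi=\sum\phi_j$, with $\phi_j$ supported in $B(x_j,4\rho)\cap\supp\phi$ and $\sum\|\phi_j\|_{M,h}^2\leq C\|\phi\|_{M,h}^2$. Each element of $\Gamma_S$ occurs boundedly many times among the $\gamma_j$, and we merge the terms in which it is repeated. By conformality,
\[
\cjg T,\phi\cjd=\cjg T,\Phi\cjd,\qquad\Phi=\sum_jU_s(\gamma_j)\phi_j .
\]
By \eqref{mob}, \eqref{poles} and Lemma \ref{zoom}, the function $\Phi$ has the form \eqref{Phi}, with
\[
p_j=p_{\gamma_j},\qquad a_j=c_{\gamma_j}^{it}\,|\gamma_j'|^\sigma\,\phi_j\circ\gamma_j .
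\]
Moreover $\supp\Phi\subset\Lambda(C\ell)$, and a change of variables gives
\begin{equation}\label{AM}
\mc A_M\leq C\rho^{\sigma-n/2}\|\phi\|_{M,h}.
\end{equation}

By Lemma \ref{sums}(ii), we have $|\cjg V,\Phi\cjd|\leq C\rho^{\kappa/4}\mc A_M$. Only the blocks $W_r$ with $r\leq C\ell$ meet the support of $\Phi$, and we bound them in two ways. First, (ii) and \eqref{blocks} give
\[
|\cjg W_r,\Phi\cjd|\leq C\theta\,(r/h)^{n+1}\rho^{\kappa/4}\mc A_M .
\]
Second, $W_r$ consists of $\mc O(r^{-\delta})$ point masses of size $\mc O(|\varepsilon|r^\sigma)$ at $cr$-separated points. So (iii) gives, once $\sigma-n/2\leq(\delta-k)/4$,
\[
|\cjg W_r,\Phi\cjd|\leq C|\varepsilon|r^{\sigma-\frac{n+\delta}2}(r/h)^{k/2}\mc A_M\leq C\theta\,(r/h)^{-(\delta-k)/4}\mc A_M .
\]
We use the first bound when $(r/h)^{n+1}\leq\rho^{-\kappa/8}$, and the second one otherwise. Summing over dyadic $r$, we obtain $|\cjg T,\Phi\cjd|\leq C\rho^{2c_1}\mc A_M$, with $c_1>0$ depending only on $n,\delta,k$. Since $\sigma\to n/2$, the lemma follows from \eqref{AM}.
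\end{proof}

What remains is a layer of thickness $\mc O(h)$ around $S$, where the ordinary uncertainty principle applies.

\begin{lemma}\label{nomass}
We have $\nu(\{(x,y);\ x,y\in S\})=0$.
\end{lemma}
\begin{proof}
The function $v=\psi_h*V$ is bounded in $L^2$ and supported in $\Lambda'=\Lambda((C_0+1)h)$. The convolution $f\mapsto\psi_h(-\,\cdot)*f$ is uniformly bounded from $L^2$ to the norm $\|\cdot\|_{M,h}$, and it enlarges supports by at most $h/2$. By duality, Lemma \ref{shell} shows that the $L^2$ norm of $\psi_h*T$ on $\Lambda'\cap\{\rho\leq\dist(\cdot,S)\leq2\rho\}$ is $\mc O(\rho^{c_1})$ for $R_0h\leq\rho\leq\rho_0$.

On $\Lambda'$, the difference $\psi_h*T-v$ involves only blocks $W_r$ with $r\leq Ch$, so its $L^2$ norm there is $\mc O(\theta)$. Summing over dyadic shells, we get for $\rho\leq\rho_0$
\begin{equation}\label{layer}
\|v\|_{L^2(S(\rho)\setminus S(R_0h))}\leq C\rho^{c_1}+C\theta .
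\end{equation}

Let $x_S$ and $r_S$ be the centre and radius of $S$. Fix $z\in\rr^n$, and let $f\in C_0^\infty$ be supported in the open set
\[
\{x;\ |z\cdot(x-x_S)|>2R_0|x-x_S|\}.
\]
For $h$ small and $x\in\supp f$, the distances from $x$ and from $x+hz$ to $x_S$ differ by more than $2R_0h$. So these two points cannot both lie in $S(R_0h)$. Let $0\leq\chi_\rho\leq1$ be a smooth cutoff, equal to $1$ on $S$ and supported in $S(\rho/2)$. By \eqref{defect}, \eqref{layer} and the Cauchy--Schwarz inequality,
\[
\Big|\int f(x)\chi_\rho(x)\,e^{iz\cdot\eta}|\hat\psi(\eta)|^2d\nu\Big|\leq C\rho^{c_1}\|f\|_{L^\infty}.
\]
We let $\rho\to0$, and then vary $f$ and $z$ in countable dense families. For $\bar\nu$-almost every $x\in S$, we obtain
\[
\int e^{iz\cdot\eta}|\hat\psi(\eta)|^2d\nu_x(\eta)=0\qquad\text{whenever }|z\cdot(x-x_S)|>2R_0r_S .
\]
Thus the image of the finite measure $|\hat\psi|^2\nu_x$ under $\eta\mapsto\eta\cdot(x-x_S)$ has compactly supported Fourier transform, and so has no atom. On the other hand, for $y\in S\setminus\{x\}$, the relation $|y-x_S|=|x-x_S|$ reads $\eta_x(y)\cdot(x-x_S)=1$. Hence $\nu_x(\eta_x(S\setminus\{x\}))=0$.
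\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemmas \ref{circles} and \ref{spheres}, the measure $\nu$ is carried by a countable union of sets $S\times S$ with $S$ periodic. Lemma \ref{nomass} then gives $\nu=0$, which contradicts Lemma \ref{invariant}.
\end{proof}

\section{Essential spectral gap}

\begin{proof}[Proof of Theorem \ref{main3}]
By complex conjugation, it suffices to treat $t>0$. We cover the closure of $\mc B$ by finitely many balls $D$ as in \S2.1. We choose $\beta<\min(1/4,(n-\delta)/2)$ and $t_0$ so that Proposition \ref{key} holds for each of them.

In the region $|\sigma-n/2|\leq\beta$, $t\geq t_0$, the family $T_s$ has no pole, so $E_X(s;\cdot,\xi)$ has none either. We apply \eqref{Q} with $A=|\chi|^2$. Together with Proposition \ref{key} and \eqref{blocks}, it gives
\[
\|\chi E_X(s;\cdot,\xi)\|_{L^2}\leq Ch^{n/2}\Big(\|V\|_*+\sum_r\|W_r\|_*\Big)\leq C\sum_{h\leq r\leq1}r^{\sigma-\delta/2}\leq C,
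\]
uniformly in $\xi\in\mc B$. The same bound holds for $E_X(n-s;\cdot,\xi)=\overline{E_X(n-\bar s;\cdot,\xi)}$.

By \eqref{green}, the operator $\chi(R_X(s)-R_X(n-s))\chi$ is therefore holomorphic in this region, with norm $\mc O(t^{n-1})$. Since $R_X$ has no non-real pole in $\sigma\geq n/2$, it has no pole in $\sigma\geq n/2-\beta$, $t\geq t_0$.

The spectral theorem bounds $\|R_X(s)\|$ by $(2t|\sigma-n/2|)^{-1}$ when $\sigma>n/2$, and it bounds $\|R_X(n-s)\|$ by the same quantity when $\sigma<n/2$. In both cases
\[
\|\chi R_X(s)\chi\|\leq Ct^{n-1}|\sigma-n/2|^{-1}.
\]
The function $\|\chi R_X(s)\chi\|^{1/2}$ is subharmonic, and $|\sigma-n/2|^{-1/2}$ is locally integrable. Averaging over discs of radius $\beta/2$ gives the stated bound, with $\beta/2$ and $t_0+1$ in place of $\beta$ and $t_0$.
\end{proof}

\end{document}
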